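# Integral Kleinian sphere packings: prescribed configurations, prescribed bends, and the local–global principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovich and Kontorovich classified the supergroups of superintegral Kleinian packings up to commensurability. We strengthen their theorem in two ways. We determine exactly which finite configurations of balls occur in integral and in superintegral Kleinian packings, with the commensurability class prescribed in the superintegral case. We also show that, in dimension n ≥ 3, every class in their theorem contains a packing whose bends are exactly 0, 1, 2, 3, …. Finally, we prove the asymptotic local–global principle for every integral Kleinian packing of dimension n ≥ 4.

## 1. Introduction

### Definitions

Let n ≥ 2 and Sⁿ = ℝⁿ ∪ {∞} = ∂ℍⁿ⁺¹. A *ball* is a closed round ball in Sⁿ. Its *bend* is the reciprocal of its signed radius. The bend is zero for a half-space, and negative when ∞ is an interior point.

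A *packing* P is an infinite set of balls with disjoint interiors and dense union. It is *Kleinian* if the complement of the open balls is the limit set of a geometrically finite group Γ, called a *symmetry group*. Let Γ_P be generated by the reflections in the spheres of P. The *supergroup* is Γ̃ = ⟨Γ, Γ_P⟩. The packing is *integral* if its bends are integers, and *superintegral* if all bends in the *superpacking* Γ_P·P are integers.

Give ℝ ⊕ ℝⁿ ⊕ ℝ the quadratic form q(m,y,k) = |y|² − mk, with bilinear form ⟨·,·⟩. We identify balls with *unit vectors*, meaning vectors v with q(v) = 1. The ball with centre z and signed radius r is

$$v=\big(1/r,\ z/r,\ (|z|^2-r^2)/r\big).$$

The half-space {z·ν ≥ h}, with |ν| = 1, is (0,ν,2h). The bend of v is ⟨v,b⟩, where b = (0,0,−2). The *inversive distance* of two balls is

$$-\langle v,v'\rangle=\frac{|z-z'|^2-r^2-r'^2}{2rr'}.$$

A *rational form* is the ℚ-span V of a basis of ℝⁿ⁺² with rational Gram matrix. For a full ℤ-lattice L ⊂ V, let O⁺(L) be its stabilizer in Isom(ℍⁿ⁺¹) = O⁺(q). This is a lattice whose commensurability class depends only on V. Up to conjugacy, the non-uniform ℚ-arithmetic classes of simplest type are exactly those given by rational forms containing b. Commensurability always allows conjugation.

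### Previous results

**Classification Theorem** (Kapovich–Kontorovich [KK]). *A lattice in Isom(ℍⁿ⁺¹) is commensurable to a supergroup of a superintegral Kleinian packing if and only if it is a non-uniform ℚ-arithmetic lattice of simplest type.*

This theorem does not say which configurations or which bends occur. The following was known about these questions.

*Configurations.* Packings with reflective symmetry groups are studied in [KN, BKK]. Superintegral ones exist only for n ≤ 18 [BKK], and the superintegral polyhedral circle packings are classified in [AP]. A packing has the *Apollonian property* if each ball belongs to a cluster of n+2 mutually tangent balls. Beyond the classical cases n = 2, 3, Baragar found such packings in several low dimensions, including 4 ≤ n ≤ 9; see [Ba1, Ba2].

*Bends.* An integer is *admissible* if it is congruent to a bend modulo every integer. The *local–global principle* asserts that all sufficiently large admissible integers are bends. For n = 2 there are density-one results [BK, FSZ], but the principle fails in general [HKRS]. For n = 3, Kontorovich proved it for Soddy packings [Ko]; see [Di, N] for orthoplicial packings. Jones [J, §7] conjectures it for certain further Kleinian packings. I know of no earlier result covering all integral Kleinian packings of any one dimension.

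### New results

**Theorem A.** *Let n ≥ 2. Let C be a finite set of balls with disjoint interiors, no two complementary and not all of bend zero.*

1. *C is contained in an integral Kleinian packing if and only if its bends are integers and its inversive distances are rational.*
2. *C is contained in a superintegral Kleinian packing if and only if its bends are integers and its inversive distances lie in ½ℤ.*
3. *In case 2, some rational form V contains C and b. For every such V, the packing P and its symmetry group Γ can be chosen so that P = ΓC and the supergroup lies in the commensurability class of V.*

Every rational form containing b contains a ball of bend 1, namely b′ + b/2, where b′ ∈ V is null and ⟨b,b′⟩ = 1. So the existence half of the Classification Theorem is the case |C| = 1.

**Corollary.** *In every dimension n ≥ 2:*

1. *there is a superintegral Kleinian packing with the Apollonian property and a transitive symmetry group;*
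2. *infinitely many commensurability classes of non-arithmetic lattices contain supergroups of integral Kleinian packings.*

**Theorem B.** *Let n ≥ 3. A lattice in Isom(ℍⁿ⁺¹) is non-uniform and ℚ-arithmetic of simplest type if and only if it is commensurable to a supergroup of a superintegral Kleinian packing whose set of bends is exactly {0, 1, 2, 3, …}.*

**Theorem C.** *Let P be any integral Kleinian packing of Sⁿ with n ≥ 4. There is an integer M ≥ 1 such that every sufficiently large integer congruent modulo M to a bend of P is itself a bend of P. In particular, the local–global principle holds for P.*

*The same is true for n = 3 if a symmetry group has a cusp of rank 3.*

Theorem C assumes neither superintegrality nor that any subgroup of Γ is a congruence subgroup. Its threshold is ineffective. We do not settle Theorem B for n = 2, or Theorem C for general packings with n = 3.

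Separating hyperplanes by congruence subgroups is an idea of Millson [M], used for prescribed hyperplanes by Agol [A] and Belolipetsky–Thomson [BT]. Finding values of quadratic polynomials among the bends is the approach of Sarnak [Sa] and [BK, Ko]. Here we use three polynomials at once, so that their common exceptions become integral points on curves of genus one.

## 2. Preliminaries

For a unit vector v, let H_v ⊂ ℍⁿ⁺¹ be the corresponding hyperplane. Let D_v be the closed half-space whose ideal boundary is the ball v, and let R_v(w) = w − 2⟨w,v⟩v. The hyperplanes H_v and H_w are disjoint or equal exactly when |⟨v,w⟩| ≥ 1. The hyperplanes of the unit vectors in a ℤ-lattice form a locally finite family.

Let P be Kleinian with symmetry group Γ. Let Π be the complement in ℍⁿ⁺¹ of the interiors of the D_v, v ∈ P. We use three standard facts.

**(F1)** Γ permutes P, the polyhedron Π is a fundamental domain for Γ_P, and Γ̃ = Γ_P ⋊ Γ is a lattice [KK, Structure Theorem]. The facets of the tiles gΠ are entire hyperplanes, and are pairwise disjoint or equal.

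**(F2)** The Zariski closure of Γ contains SO(q), because the limit set lies in no proper subsphere.

**(F3)** The stabilizer Γ_v of v ∈ P acts on H_v with finite covolume.

To see (F3), choose a Γ̃-invariant family of disjoint open horoballs on whose complement Γ̃ acts cocompactly. If H_v meets one of them, then R_v preserves it, so H_v passes through its centre. The translates of H_v are locally finite. Hence the stabilizer of v in Γ̃ acts cocompactly on H_v minus the horoballs, and so with finite covolume on H_v. This stabilizer preserves Π, so it lies in Γ.

The next lemma is essentially the subarithmeticity argument of [KK].

**Lemma 1.** *Suppose the Zariski closure of G < O⁺(q) contains SO(q). Let X be a nonempty G-invariant set of unit vectors with integer bends. Then X ∪ Gb spans a full ℤ-lattice in a rational form V.*

*Proof.* By irreducibility, X and Gb each span ℝⁿ⁺². Also ⟨X,Gb⟩ ⊂ ℤ. So ℤX is a full lattice and Gb lies in its dual. Put V = ℚX. The G-invariant quadratic forms make up a line, which is defined over ℚ with respect to V. Since q = 1 on X, the form q is rational on V. The dual of ℤX is therefore a lattice in V. ∎

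## 3. Completing a configuration

In this section L is a full lattice in a rational form.

**Lemma 2.** *Let G have finite index in O⁺(L). Let 𝒲 = −𝒲 ⊂ L be a nonempty finite union of G-orbits of unit vectors, with |⟨v,w⟩| ≥ 1 for all v, w ∈ 𝒲. Call the H_v, v ∈ 𝒲, walls, and call the closures of the components of their complement chambers.*

*For a chamber Π, let P = {v ∈ 𝒲 : D_v ∩ Π = H_v}. Then P is a Kleinian packing with symmetry group Γ = Stab_G(Π). Any element of G taking a member of P to a member of P lies in Γ.*

*Proof.* The walls are disjoint and locally finite. So each v ∈ 𝒲 belongs to the set P of exactly one chamber, which proves the last assertion. The D_v, v ∈ P, are disjoint, and Π is the complement of their interiors.

Since G is a lattice, the orbit of a point on a wall accumulates at every point of Sⁿ. Thus Π contains no half-space, and the balls of P have dense union. Two of these balls meet in at most one point, so finitely many cannot cover Sⁿ. Hence P is infinite.

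For v ∈ P, the stabilizer G_v lies in Γ. It is commensurable with O⁺(L ∩ v^⊥), so it acts on H_v with finite covolume. The limit set of Γ therefore contains every sphere of P. It is also contained in the ideal boundary of Π. By density of the balls, it equals the complement of the open balls.

The quotient int(Π)/Γ embeds in ℍⁿ⁺¹/G, so it has finite volume. There are finitely many Γ-orbits of facets, each with quotient of finite area. So the 1-neighbourhood of Π has finite volume modulo Γ. Since Π contains the convex hull of the limit set, and Γ is virtually torsion-free, Γ is geometrically finite. ∎

**Proposition 3.** *Let A < O⁺(L) be finitely generated. Let C₀ ⊂ L be a nonempty finite set of unit vectors, and put C = AC₀. Assume:*

- *(i) the balls of C have disjoint interiors, and no two are complementary;*
- *(ii) for some N₀ ≥ 1, all unit vectors v, w ∈ C + N₀L satisfy |⟨v,w⟩| ≥ 1;*
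- *(iii) each unit vector in L ∖ C lies outside C + NL for some N ≥ 1.*

*Then C lies in a Kleinian packing P ⊂ L with a symmetry group Γ satisfying A ≤ Γ ≤ O⁺(L).*

*If q(L) ⊂ ℤ, then the superpacking lies in L and the supergroup has finite index in O⁺(L). In this case we can also arrange that P = ΓC.*

*Proof.* Let Ω be the complement of the union of the D_v, v ∈ C. By (i), Ω is a nonempty open convex A-invariant set, and its closure contains each H_v, v ∈ C.

Choose o ∈ Ω, and choose x_v ∈ H_v for each v ∈ C₀. Let K be the union of the segments [o,x_v] and the segments [o,ao], where a runs through a finite generating set of A. Then K is compact. The set K′ obtained by deleting the points x_v is connected and lies in Ω.

Only finitely many unit vectors w ∈ L have H_w ∩ K ≠ ∅. By (iii), there is a multiple N of N₀ such that any of them lying in C + NL already lies in C. Let Δ(N) be the kernel of the action of O⁺(L) on L/NL. Put

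$$G=\Delta(N)A,\qquad \mathcal W=\pm GC_0 .$$

Since GC₀ ⊂ C + NL, condition (ii) lets us apply Lemma 2.

The only walls meeting K come from C, so no wall meets K′. Let Π be the chamber containing K′. It contains both o and ao in its interior for each generator a, so A preserves it. It contains each x_v, so its packing P contains C₀, and hence C. This proves the first assertion.

Suppose q(L) ⊂ ℤ. Then 2⟨L,L⟩ ⊂ ℤ, so reflections in unit vectors of L preserve L. Hence Γ̃ ≤ O⁺(L), and the index is finite by (F1).

To obtain P = ΓC, apply Lemma 2 again, with the group Γ̃ and the set 𝒲′ = Γ̃C₀. This set is symmetric because R_v v = −v. Its hyperplanes are disjoint or equal by (F1). The new chamber containing Π is A-invariant. It gives a packing P′ ⊃ C with a symmetry group Γ′ ≥ A. Every member of P′ is Γ̃-equivalent to a member of C₀, and hence Γ′-equivalent to it by Lemma 2. Thus P′ = Γ′C, and the previous paragraph applies to P′ as well. ∎

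### Proof of Theorem A

*Necessity.* If P is integral, Lemma 1 applied to Γ and P shows that P lies in a rational form. So its inversive distances are rational.

If P is superintegral, apply Lemma 1 to Γ̃ and the superpacking. Then Γ̃ preserves a full lattice. For v, w ∈ P we get

$$\operatorname{tr}(R_vR_w)=n-2+4\langle v,w\rangle^2\in\mathbb Z .$$

Since 2⟨v,w⟩ is rational, it is an integer.

*Sufficiency.* The set C ∪ {b} has rational Gram matrix. Some bend is nonzero, so its real span contains a hyperbolic plane and is nondegenerate. Choose a basis of this span from C ∪ {b}. The remaining members are rational combinations of that basis. Adjoining an orthonormal basis of the orthogonal complement gives a rational form containing C and b.

Let V be any such form, and let L₀ be a full lattice in V. Put L = ℤC + N₁L₀. For N₁ sufficiently divisible, ⟨L,b⟩ ⊂ ℤ. In case 2 we may also assume that q(L) ⊂ ℤ.

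Apply Proposition 3 with A trivial. Condition (i) is assumed, and (iii) holds because C is finite. For (ii), choose d ≥ 1 with d⟨L,L⟩ ⊂ ℤ. Changing v, w ∈ C by elements of N₀L changes ⟨v,w⟩ by a multiple of N₀/d. For large N₀, the new value either equals the old one or has absolute value greater than 1. This proves (ii), and the proposition gives all three assertions. ∎

### Proof of the Corollary

(1) Let C consist of the half-spaces {z_n ≥ 1} and {z_n ≤ −1}, together with n unit balls centred at the vertices of a regular simplex of edge 2 in {z_n = 0}. These n+2 balls are mutually tangent. Their Gram matrix has diagonal entries 1 and all other entries −1, and it is nonsingular.

So L = ℤC is a full lattice, with q(L) ⊂ ℤ and ⟨L,b⟩ ⊂ ℤ. The permutations of C preserve q and fix the timelike vector ∑_{v∈C} v. They therefore form a subgroup A of O⁺(L). Conditions (i)–(iii) hold as above. Proposition 3 gives a superintegral packing P = ΓC with Γ ≥ A. The group Γ is transitive on P, and every ball lies in a translate of C.

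(2) For an odd prime ℓ, apply Theorem A(1) to two unit balls v, w whose centres are at distance 2 + 1/ℓ. The trace of R_vR_w is not ℓ-integral.

By Lemma 1, the supergroup is a finitely generated subgroup of O(V) for a rational form V. So there are only finitely many primes at which some eigenvalue of one of its elements is non-integral. This set of primes is a commensurability invariant, and it is empty for arithmetic lattices. Here it contains the arbitrary odd prime ℓ. ∎

## 4. Three ternary polynomials

Call f ∈ ℤ[x₁,x₂,x₃] *definite* if it has degree two and its quadratic part Q is positive definite. Write

$$f(x)=Q(x-x_0)+c(f),\qquad x_0\in\mathbb Q^3,\quad c(f)\in\mathbb Q.$$

Let Σ(f) be the set of primes dividing twice the determinant of the Hessian of f. Define the local densities

$$\sigma_\ell(m)=\lim_{j\to\infty}\ell^{-2j}\,\#\{x \bmod \ell^j: f(x)\equiv m \bmod \ell^j\}.$$

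We use the following known theorem.

**Ternary Theorem** (Siegel; Duke [Du]; Duke–Schulze-Pillot [DS]). *Let f be definite and c = c(f). There are constants κ, η > 0 and a finite set of classes in ℚ^×/ℚ^{×2} with the following property. If m > c is an integer and m − c lies in none of these classes, then*

$$\#\{x\in\mathbb Z^3:f(x)=m\}=\kappa\sqrt{m-c}\,\prod_\ell\sigma_\ell(m)+O_f\big((m-c)^{1/2-\eta}\big).$$

To match this with the literature, let D be the least common denominator of x₀. We are counting representations of k = D²(m − c) by Q on the coset −Dx₀ + Dℤ³. The theta series of this coset has weight 3/2 and splits into three parts (see [KaKi]).

- The Eisenstein part gives the main term, by Siegel's formula for cosets [Sh].
- The unary theta part is supported on finitely many square classes.
- The remaining cusp form has coefficients O(k^{1/2−η}). This is Duke's bound, extended to all k by the Shimura lift; see also [BHM] for arbitrary nebentypus.

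Say that f *regularly covers* a set 𝓜 ⊂ ℤ if, for every ℓ ∈ Σ(f), there is a compact set X_ℓ ⊂ ℤ_ℓ³ containing no critical point of f such that 𝓜 ⊂ f(X_ℓ).

If f mod ℓ has degree exactly one, then X_ℓ = ℤ_ℓ³ works for every 𝓜, by Hensel's lemma.

**Proposition 4.** *Suppose that definite polynomials f₁, f₂, f₃ each regularly cover 𝓜, and that the numbers c(f_i) are distinct. Then every sufficiently large m ∈ 𝓜 lies in some f_i(ℤ³).*

*Proof.* Fix f = f_i and a large m ∈ 𝓜, and put k = D²(m − c(f)) as above.

Let ℓ ∈ Σ(f). By compactness there is a j such that, at every point of X_ℓ, some partial derivative of f has valuation at most j. Start at a solution of f(x) = m in X_ℓ. We may change the other two coordinates by arbitrary multiples of ℓ^{2j+1}, and then solve for the remaining coordinate by Hensel's lemma. Hence σ_ℓ(m) ≥ ℓ^{−2(2j+1)}, uniformly in m.

Let ℓ ∉ Σ(f). Over ℤ_ℓ the equation is equivalent to Q(y) = k, with Q unimodular. If ℓ ∤ k, then σ_ℓ(m) = 1 + χ(ℓ)/ℓ, where χ is the character of the imaginary quadratic field ℚ(√(−k det Q)). If ℓ | k, the ℓ² − 1 nonzero solutions modulo ℓ give σ_ℓ(m) ≥ 1 − ℓ⁻².

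Siegel's lower bound for L(1,χ) now gives

$$\prod_\ell\sigma_\ell(m)\gg L(1,\chi)\prod_{\ell\mid k}(1-1/\ell)\gg_\varepsilon m^{-\varepsilon}.$$

So f_i represents every large m ∈ 𝓜 for which m − c(f_i) avoids finitely many square classes.

A large m ∈ 𝓜 missed by all three polynomials therefore satisfies

$$(m-c(f_1))(m-c(f_2))(m-c(f_3))=t\,y^2,$$

with y ∈ ℚ and t in a fixed finite subset of ℚ^×. The denominator of y is bounded, and the cubic has distinct roots. By Siegel's theorem on integral points of curves of genus one, there are only finitely many such m. ∎

## 5. Proof of Theorem B

The "if" direction is part of the Classification Theorem.

Conversely, take an isotropic rational quadratic space defining the given class. Write it as the orthogonal sum of a hyperbolic plane and a positive definite space. Rescaling the form does not change its orthogonal group, so we may assume that the definite summand contains a unit vector e. The class then contains O⁺(L), where

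$$L=\mathbb Z\oplus\Lambda_0\oplus4\mathbb Z$$

and Λ₀ ⊂ ℝⁿ is a full lattice that has integer inner products and contains e. We have q(L) ⊂ ℤ and ⟨L,b⟩ ⊂ ℤ.

Choose a rank-three sublattice Λ ⊂ Λ₀ containing e. For x ∈ Λ define

$$a_x(m,y,k)=\big(m+x\cdot y+\tfrac k4|x|^2,\ \ y+\tfrac k2x,\ \ k\big).$$

These maps form a subgroup A ≅ ℤ³ of O⁺(L). Inversion in the unit sphere interchanges m and k, and it conjugates a_x to translation by x/2.

For integers m ≥ 1 and s ≥ 2, put

$$w_{m,s}=\big(m,\ (2ms+1)e,\ 4s(ms+1)\big)\in L .$$

This is the ball of bend m whose diameter is the segment from 2se to (2s + 2/m)e. The bend of a_x w_{1,s} is

$$f_s(x)=1+(2s+1)\,e\cdot x+s(s+1)|x|^2,\qquad c(f_s)=-\frac1{4s(s+1)}.$$

Let d be twice the Gram determinant of Λ, and let s ∈ {d, 2d, 3d}. Every ℓ ∈ Σ(f_s) divides s(s+1). For such ℓ we have 2s+1 ≡ ±1 mod ℓ, so f_s mod ℓ has degree one. Thus f_s regularly covers ℤ. By Proposition 4, there is an m₀ such that these three polynomials together represent every integer greater than m₀.

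Let C₀ consist of:

- the three balls w_{1,d}, w_{1,2d} and w_{1,3d};
- the balls w_{m,3d+m} for 1 ≤ m ≤ m₀;
- the half-space (0,−e,8) = {z·e ≤ −4}.

Every nonnegative integer is a bend of C = AC₀. We check the hypotheses of Proposition 3.

(i) The balls of C₀ have disjoint interiors and lie in {|z| ≥ 4} ∪ {∞}. After inversion they lie in the ball {|z| ≤ 1/4}. The translates of that ball by ½Λ have disjoint interiors, because nonzero vectors of Λ have length at least 1.

(ii) Every (m,y,k) ∈ C + 2L has y ∈ e + 2Λ₀ and 4 | k. The inner product y·y′ − (mk′ + m′k)/2 of two such vectors is therefore an odd integer. So N₀ = 2 works.

(iii) Each (m,y,k) ∈ C₀ has k ≠ 0. Its A-orbit is exactly the set of unit vectors (m′,y′,k) with y′ ∈ y + (k/2)Λ, since q = 1 then determines m′. So C is the set of unit vectors in a finite union of cosets of subgroups of L. Such a union is closed in the profinite topology of L, which gives (iii).

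Proposition 3 gives a superintegral Kleinian packing P ⊃ C whose supergroup has finite index in O⁺(L). Since P contains a half-space, no ball of P has ∞ in its interior. So P has no negative bend. ∎

## 6. Proof of Theorem C

By Lemma 1, P and b lie in a Γ-invariant full lattice L in a rational form V. Replace Γ by Γ ∩ SO(V). Let Γ(N) be the kernel of its action on L/NL. By (F2), every Γ(N) is Zariski dense in the connected group SO(V). This group is absolutely almost simple, because dim V ≥ 5.

### Step 1. Polynomials whose values are bends

For a nonzero null vector p and a vector x ⊥ p, consider the unipotent isometry

$$u_x(w)=w+\langle w,p\rangle x-\langle w,x\rangle p-\tfrac12q(x)\langle w,p\rangle p .$$

We claim that there are a nonzero null vector p ∈ V and a positive definite rank-three lattice Λ ⊂ V ∩ p^⊥ such that u_x ∈ Γ for all x ∈ Λ.

Suppose n ≥ 4, and take v ∈ P. By (F3), Γ_v has finite index in O⁺(L ∩ v^⊥). The space V ∩ v^⊥ is indefinite of dimension n+1 ≥ 5, so by Meyer's theorem it contains a hyperbolic plane. Let p be a null vector in that plane. The orthogonal complement of the plane in V ∩ v^⊥ is positive definite of dimension n−1 ≥ 3. A sufficiently divisible rank-three lattice in it serves as Λ.

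Suppose instead that Γ has a cusp of rank three. The eigenvalues of its parabolic elements are algebraic integers all of whose conjugates have modulus one, so they are roots of unity. The cusp group therefore contains a unipotent subgroup ℤ³. Its fixed null line is rational, and its elements have the form u_x. This proves the claim.

For (v,w) ∈ P × Γb, put α = ⟨v,p⟩ and β = ⟨w,p⟩. Define

$$f_{v,w}(x)=\langle u_xv,w\rangle=\langle v,w\rangle+\langle \alpha w-\beta v,\,x\rangle-\tfrac12\alpha\beta\,q(x),\qquad x\in\Lambda. \tag{1}$$

If w = γb, this is the bend of γ⁻¹u_x v. So **every value of f_{v,w} is a bend of P.** In particular the values are integers. Replace Λ by 2Λ, so that all these polynomials have integer coefficients in a basis of Λ.

At most one ball of P has negative bend, so f_{v,w} is bounded below on Λ. If αβ ≠ 0, it is therefore definite. Its real minimum is

$$c(v,w)=\langle v,w\rangle+\frac{q(\pi(\alpha w-\beta v))}{2\alpha\beta}, \tag{2}$$

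where π is orthogonal projection onto ℚΛ.

### Step 2. A coprimality lemma

Let S₀ consist of 2 and the finitely many primes at which L is not unimodular. For a subspace E ⊂ V and a prime ℓ ∉ S₀, say that *E detects w ∈ L at ℓ* if ⟨w,e⟩ is an ℓ-adic unit for some e ∈ E ∩ L.

**Lemma 5.** *For each nonzero subspace E ⊂ V there is a finite set of primes S_E ⊃ S₀ with the following property. Let w ∈ L and N ≥ 1. Let T be a set of primes ℓ ∉ S_E with ℓ ∤ N and w ∉ ℓL. Suppose that T is finite or that dim E ≥ 3. Then there is γ ∈ Γ(N) such that E detects γw at every ℓ ∈ T.*

*Proof.* We use downward induction on dim E. For E = V, take S_E = S₀ and γ = 1.

Let E ≠ V. The Γ-conjugates of the u_x generate an infinite normal subgroup of Γ. This subgroup is Zariski dense in SO(V), so it acts irreducibly. Hence some such conjugate u has uE ≠ E. We have (u−1)³ = 0, and u fixes pointwise a subspace of codimension two.

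Put E′ = E + uE + u²E, which is strictly larger than E. Let S_E consist of S_{E′} and the primes dividing the index of ∑_{i=0}^2 uⁱ(E ∩ L) in E′ ∩ L. We first prove:

> (∗) If E′ detects w′ at every prime of a finite set T₀ ⊂ T, then there is t ∈ ℤ such that uᵗ ∈ Γ(N) and E detects u⁻ᵗw′ at every prime of T₀.

For each ℓ ∈ T₀ there are i_ℓ ∈ {0,1,2} and e_ℓ ∈ E ∩ L such that ⟨w′,u^{i_ℓ}e_ℓ⟩ is a unit at ℓ. Choose t ≡ 0 mod 2N with t ≡ i_ℓ mod ℓ for all ℓ ∈ T₀. The formula

$$u^t=1+t(u-1)+\tbinom t2(u-1)^2$$

shows that uᵗ ≡ 1 mod N and uᵗ ≡ u^{i_ℓ} mod ℓ. This proves (∗). Together with the induction hypothesis for E′, it settles the case of finite T.

Now let T be infinite and dim E ≥ 3. Choose a nonzero e ∈ E ∩ L fixed by u. Since Γ(N) acts irreducibly, we may move w by Γ(N) so that ⟨w,e⟩ ≠ 0. Choose a prime ℓ₀ ∉ S_E at which ⟨w,e⟩ is a unit.

Apply the induction hypothesis to E′, the modulus Nℓ₀ and the set T ∖ {ℓ₀}. We obtain w′ ∈ Γ(Nℓ₀)w that is detected by E′ throughout T ∖ {ℓ₀}. The number ⟨w′,e⟩ is still a unit at ℓ₀, so it is nonzero. Hence the set T₀ of primes in T at which it is not a unit is finite and omits ℓ₀.

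Apply (∗) to T₀. At the other primes of T, the vector u⁻ᵗw′ is detected by e, because ⟨u⁻ᵗw′,e⟩ = ⟨w′,e⟩. ∎

### Step 3. Removing obstructions outside a fixed set of primes

Put E = ℚp ⊕ ℚΛ. Fix a finite set of primes S ⊃ S_E ∪ S_{ℚp} such that, for every ℓ ∉ S:

- b ∉ ℓL;
- Λ is unimodular at ℓ;
- (ℤp ⊕ Λ) ⊗ ℤ_ℓ = (E ∩ L) ⊗ ℤ_ℓ.

For ℓ ∉ S, no member of P ∪ Γb lies in ℓL. Call (v,w) ∈ P × Γb *good* if αβ ≠ 0 and f_{v,w} mod ℓ has degree exactly one for every prime ℓ ∉ S dividing αβ.

**Lemma 6.** *Let (v,w) ∈ P × Γb. Let N be a product of powers of primes in S, and let Φ ⊂ ℚ be finite. Then Γ(N)v × Γ(N)w contains a good pair (v′,w′) with c(v′,w′) ∉ Φ.*

*Proof.* We move v and w several times, keeping the same names. By irreducibility, first arrange α ≠ 0.

For this v, formula (2) defines a rational function of w on the null cone. It is nonconstant. Indeed, for λ ≠ 0 the vector w = λ(v − p/(2α)) is null, and it gives β = λα and c(v,w) = λ/2. The orbit Γ(N)w is Zariski dense in the cone. So we can arrange β ≠ 0 and c(v,w) ∉ Φ.

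Choose ℓ₀ ∉ S at which α, β and all the differences c(v,w) − φ, for φ ∈ Φ, are units. By (2), they remain units if v and w change by elements of ℓ₀L. All further moves will lie in Γ(Nℓ₀). Let T be the set of primes outside S ∪ {ℓ₀}. Apply Lemma 5 three times.

1. Move w so that E detects it throughout T. Let T₁ be the finite set of primes in T dividing the new β.
2. Using the subspace ℚp, move v so that α is a unit throughout T₁.
3. Using the modulus Nℓ₀∏_{ℓ∈T₁} ℓ, move v so that E detects it throughout T ∖ T₁.

Let ℓ ∉ S divide αβ. Then ℓ ∈ T, and the quadratic part of (1) vanishes modulo ℓ.

If ℓ ∈ T₁, the linear part is congruent to α⟨w,x⟩, with α a unit. It is nonzero modulo ℓ, because E detects w while ⟨w,p⟩ ≡ 0.

If ℓ ∉ T₁, then ℓ divides α, and the linear part is congruent to −β⟨v,x⟩, with β a unit. It is nonzero modulo ℓ, because E detects v while ⟨v,p⟩ ≡ 0.

So the pair is good. ∎

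### Step 4. The primes in S

Let 𝓑 be the closure of the set of bends in the compact ring ℤ_S = ∏_{ℓ∈S} ℤ_ℓ.

**Lemma 7.** *For each μ ∈ 𝓑 there is a product M_μ of powers of primes in S such that every sufficiently large integer m ≡ μ mod M_μ is a bend.*

*Proof.* Choose v_i ∈ P with ⟨v_i,b⟩ → μ. Passing to a subsequence, assume that v_i converges to some v_ℓ ∈ L ⊗ ℤ_ℓ for each ℓ ∈ S. Since q(v_ℓ) = 1 and b is a nonzero null vector, v_ℓ ∧ b ≠ 0.

Let e₁ be the first basis vector of Λ. By (1),

$$\partial_1f_{v,w}(0)=\langle v,p\rangle\langle w,e_1\rangle-\langle w,p\rangle\langle v,e_1\rangle=\langle v\wedge w,\ p\wedge e_1\rangle .$$

The exterior square of V is the adjoint representation of SO(V), so it is absolutely irreducible. Hence

$$F_\ell(g)=\langle g(v_\ell\wedge b),\ p\wedge e_1\rangle$$

is a nonzero regular function on SO(V), defined over ℚ_ℓ.

Expand its coefficients in a ℚ-basis of their span. This shows that its rational zeros lie in a proper subvariety defined over ℚ. Finitely many proper subvarieties cannot cover the Zariski dense group Γ. So there is γ ∈ Γ with F_ℓ(γ) ≠ 0 for all ℓ ∈ S.

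Each F_ℓ(γ) is a limit of integers. Let j_ℓ ≥ 0 be its valuation, and put M_μ = ∏_{ℓ∈S} ℓ^{2j_ℓ+1}. For large i, the polynomial f attached to (v,w) = (γv_i,γb) satisfies

$$f(0)\equiv\mu \pmod{M_\mu},\qquad \operatorname{ord}_\ell\partial_1f(0)=j_\ell\quad(\ell\in S). \tag{3}$$

Fix such an i. If N is a sufficiently high power of ∏_{ℓ∈S} ℓ, then (3) holds for every pair in Γ(N)v × Γ(N)w. Three applications of Lemma 6 give three good pairs in this set whose polynomials have distinct minima.

Let f be one of these polynomials. We check that it regularly covers 𝓜 = {m ∈ ℤ : m ≡ μ mod M_μ}.

For ℓ ∈ S, take X_ℓ = ℓ^{j_ℓ+1}ℤ_ℓ³. Since f has integer coefficients, ∂₁f has valuation j_ℓ throughout X_ℓ. By (3) and Hensel's lemma in the first variable, 𝓜 ⊂ f(X_ℓ).

A prime ℓ ∈ Σ(f) ∖ S divides αβ. Since the pair is good, f mod ℓ has degree one, and X_ℓ = ℤ_ℓ³ works.

By Proposition 4, every large member of 𝓜 is a value of one of the three polynomials, and so it is a bend. ∎

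By compactness, finitely many of the open sets μ + M_μℤ_S cover 𝓑. Let M be the least common multiple of the corresponding M_μ. An integer congruent modulo M to a bend lies in one of these finitely many sets. By Lemma 7, it is a bend once it is sufficiently large. This proves Theorem C. ∎
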